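\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\newcommand{\eps}{\varepsilon}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\ind}{\boldsymbol 1}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\title{The Bramson correction of an arbitrary branching random walk}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider supercritical branching random walks for which the critical parameter exists, with no other assumption. We show that the second-order term in the position of the minimum is equivalent to $\log(1/q_n)$, where $q_n$ is the probability of an excursion of length $n$ for an explicit killed random walk: the spine, killed when the logarithm of the weight of its offspring exceeds its height. The survival probability of this walk gives the rate of decay of the critical additive martingale. For $\alpha$-stable spines we go further and obtain the Seneta-Heyde norming and the position of the minimum up to a tight error. The exponents are roots of a Cramér-type equation. They are not determined by the stable law, and vary continuously with the offspring distribution.
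\end{abstract}

\section{Introduction}
\subsection*{Definitions and results}

A branching random walk (BRW) starts from one particle at the origin. In each generation, every particle is replaced by a finite or infinite family of children, whose displacements from their parent form an independent copy of a fixed point process. We write $|u|$ for the generation of a particle $u$, $X_u$ for its position and $u_k$ for its ancestor in generation $k$. Set
\[
M_n=\inf_{|u|=n}X_u,\qquad W_n=\sum_{|u|=n}e^{-X_u},\qquad \varphi(t)=\log\EE\Big[\sum_{|u|=1}e^{-tX_u}\Big].
\]
The speed of $M_n$ is $-\inf_{t>0}\varphi(t)/t$, and Hammersley \cite{Ham} asked for the next term. When this infimum is finite and attained, an affine change of the positions reduces a supercritical BRW to one satisfying
\begin{equation}\tag{A}\label{A}
\varphi(0)\in(0,\infty],\qquad \varphi(1)=0=\inf_{t\in\mathbb R}\varphi(t).
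\end{equation}
The speed is then zero, $(W_n)$ is the critical additive martingale, and the question is the size of $M_n$.

The answer is known in several special cases, distinguished by the behaviour of the spinal random walk. When it is centred with finite variance, $M_n\sim\frac32\log n$ under moment assumptions (Addario-Berry and Reed \cite{AR}, Hu and Shi \cite{HS}), as Bramson \cite{Bra} had found for branching Brownian motion. Aïdékon \cite{Aid} proved convergence in law, and Aïdékon and Shi \cite{AS} proved convergence of $\sqrt nW_n$, under conditions that include $\EE[W_1\log_+^2W_1]<\infty$. For $\alpha$-stable spines, He, Liu and Zhang \cite{HLZ} and Boutaud and Maillard \cite{BM} obtained the Seneta-Heyde norming of $W_n$, and Liu and Zhang \cite{LZ} studied $M_n$ in the spectrally positive case. These three articles require
\begin{equation}\label{LlogL}
\EE[W_1\log_+^\alpha W_1]<\infty.
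\end{equation}
Spines with positive drift and a regular left tail were treated, under an $L\log L$ condition, by Barral, Hu and Madaule \cite{BHM} and by Chen and Hou \cite{CH}.

Our aim is to give one formula that holds for every BRW satisfying \eqref{A}.

\paragraph{Assumptions.}
We assume \eqref{A} throughout. Define a pair $(Y,G)$ by
\[
E[f(Y,G)]=\EE\Big[\sum_{|u|=1}e^{-X_u}f\big(X_u,\ \log_+W_1-X_u^-\big)\Big],
\]
where $x^-=(-x)\vee0$. Note that $G\ge0$, and that $H=G+Y^-$ has the size-biased law of $\log_+W_1$. Let $(Y_k,G_k,H_k)_{k\ge1}$ be independent copies. Under $P_x$, put $S_k=x+Y_1+\dots+Y_k$ and
\[
T_k=S_{k-1}-H_k=\min(S_{k-1},S_k)-G_k,\qquad \tau=\inf\{k\ge1:T_k<0\}.
\]
The survival and excursion probabilities of the killed walk are
\[
r_n(b)=P_b(\tau>n),\qquad q_n(b)=P_b(\tau>n,\ S_n\le 2b).
\]
Both are non-decreasing in $b$. By \eqref{A}, $Y$ takes both signs. Fix any $R\ge1$ such that the two events $\{1/R\le\pm Y\le R,\ G\le R\}$ have positive probability, and write $b_0=2R$, $r_n=r_n(b_0)$, $q_n=q_n(b_0)$. A hat denotes the same objects built from the \emph{reversed} pair $(-Y,G)$.

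\begin{theorem}\label{th:main}
Assume \eqref{A} and condition on survival. Then
\[
\frac{M_n}{\log(1/q_n)}\longrightarrow1\quad\text{in probability}.
\]
The convergence is almost sure if $\log(1/q_n)/\log n\to\infty$. Moreover, if $r_n\to0$, then
\[
\frac{\log W_n}{\log r_n}\longrightarrow1\quad\text{in probability}.
\]
\end{theorem}

Thus the correction depends on the offspring distribution only through the law of $(Y,G)$. The spine may oscillate or drift in either direction, and it need not have a mean or a scaling limit.

\begin{corollary}\label{cor}
Under \eqref{A}, we have $q_n=O(n^{-3/2})$ and $\log\hat q_n\sim\log q_n$. Hence $\frac32\log n$ is the smallest possible correction, and reversal leaves the correction unchanged.
\end{corollary}

\paragraph{Assumptions in the stable case.}
\begin{itemize}
\item[(B1)] $S_n/a_n$ converges in law to a strictly $\alpha$-stable variable $\mathcal X_1$, with $\alpha\in(0,2]$ and $\rho=P(\mathcal X_1>0)\in(0,1)$.
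\end{itemize}
Put $\bar\rho=1-\rho$. We take $(a_n)$ non-decreasing with $a_0=1$, and let $V\ge1$ be non-decreasing and regularly varying of index $\alpha$, with $V(a_n)\sim n$.
\begin{itemize}
\item[(B2)] $P(G>x)=O(1/V(x))$.
\item[(B3)] There is $\gamma>0$ such that, for all $s$ in a neighbourhood of $\gamma$, the limit
\[
\Psi(s)=\lim_{x\to\infty}V(x)\,E\big[(1+Y/x)^s\ind_{H\le x}-1\big]
\]
exists, is finite, and has the sign of $s-\gamma$.
\end{itemize}

\begin{theorem}\label{th:SH}
Assume \eqref{A} and (B1)--(B3). The limit $h(x)=\lim_n r_n(x)/r_n$ exists for all $x$, and
\[
h(x)=x^{\gamma+o(1)}\quad(x\to\infty),\qquad r_n\asymp 1/h(a_n)=n^{-\gamma/\alpha+o(1)}.
\]
The sums $\sum_{|u|=n}h(X_u)e^{-X_u}$ converge almost surely to a finite limit $Z_\infty$, which is almost surely positive on survival, and
\[
W_n/r_n\longrightarrow Z_\infty\quad\text{in probability}.
\]
\end{theorem}

\begin{theorem}\label{th:tight}
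Assume in addition that the reversed pair satisfies (B3), with root $\hat\gamma$. Then $q_n\asymp r_n\hat r_n/a_n$, and $M_n-\log(1/q_n)$ is tight conditionally on survival. In particular, on survival,
\[
\frac{M_n}{\log n}\longrightarrow\frac{1+\gamma+\hat\gamma}{\alpha}\quad\text{in probability}.
\]
\end{theorem}

We do not address convergence in law of the centred minimum.

\paragraph{Comments on related work.}
The sequence $(T_k)$ is a perturbed random walk. Its role in deciding whether $\lim W_n$ is degenerate is known from Lyons \cite{Lyo} and Alsmeyer and Iksanov \cite{AI}. For the Fisher-KPP equation with the Laplacian and a log-singular nonlinearity, Bouin and Henderson \cite{BH} found non-universal logarithmic delays and power-law delays. This is the closest precedent for the effect of $G$ in our results. Continuously varying exponents also occur for autoregressive sequences with logarithmic tails \cite{DHKW} and for stable processes with critical killing \cite{CKSV}.

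\subsection*{Illustration of the assumptions}

\paragraph{All pairs occur.}
Let $(Y,G')$ satisfy $G'\ge0$, $Y\not\equiv0$ and $E[e^{tY}]\ge1$ for all $t$. Put $N(y,g)=\lceil e^{g+y^+}\rceil$. With probability $e^yN(y,g)^{-1}P(Y\in dy,G'\in dg)$, let a particle have $N(y,g)$ children with displacement $y$, and otherwise let it have none. This BRW satisfies \eqref{A}, and its pair is $(Y,G)$ with $0\le G-G'\le\log2$. Such a bounded change does not affect the asymptotics of $\log q_n$ (Proposition~\ref{prop:stab}). By Corollary~\ref{cor}, the corrections for spines drifting to $-\infty$, a case left open in \cite{BM}, are therefore the same as those for spines drifting to $+\infty$.

\paragraph{Stable spines.}
Assume (B1), normalized so that $|\log E[e^{it\mathcal X_1}]|=|t|^\alpha$. Suppose that for some $c_*\ge0$,
\begin{equation}\label{hardy}
V(x)P(G>x)\to c_*,\qquad V(x)P(G>x,\ |Y|>x)\to0.
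\end{equation}
We show in Section~\ref{sec:psi} that
\begin{equation}\label{psi}
\Psi(s)=\frac1\pi\,\Gamma(\alpha-s)\,\Gamma(1+s)\,\sin\big(\pi(s-\alpha\bar\rho)\big)-c_*,\qquad 0<s<\alpha.
\end{equation}
For $\hat\Psi$, replace $\bar\rho$ by $\rho$. Both functions are convex, being limits of convex functions. Theorems~\ref{th:SH} and~\ref{th:tight} thus apply in the following cases.
\begin{enumerate}
\item[(a)] If $c_*=0$, then $\gamma=\alpha\bar\rho$, $\hat\gamma=\alpha\rho$ and $M_n\sim(1+1/\alpha)\log n$. This includes $\alpha=1$. Condition \eqref{LlogL} is not needed. Indeed it reads $E[H^\alpha]<\infty$, so it always fails when $P(Y<-x)\asymp x^{-\alpha}$.
\item[(b)] If the stable law has jumps of both signs, every $c_*\ge0$ is allowed. As $c_*$ goes from $0$ to $\infty$, the coefficient of $\log n$ increases continuously from $1+1/\alpha$ to $2+1/\alpha$.
\item[(c)] Otherwise, every $c_*<\Gamma(1+\alpha)$ is allowed. For $\alpha=2$ we have $\Psi(s)=s(s-1)-c_*$, and the coefficient is $1+\frac12\sqrt{1+4c_*}$.
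\end{enumerate}

\paragraph{Stretched exponential tails.}
As in \cite{CH}, take a number of children with finite mean, i.i.d.\ displacements independent of that number, $\EE[W_1\log_+W_1]<\infty$ and $E[Y]=\mu>0$. Let $Y$ have density $\exp(-(\lambda+o(1))|y|^\beta)$ at $-\infty$, with $\beta\in(0,1)$. Barral, Hu and Madaule \cite[Remark 1.6]{BHM} conjectured that $M_n$ has order $n^\beta$. Chen and Hou proved this, with a limit law, for $\beta<1/2$. Theorem~\ref{th:main} gives, for every $\beta\in(0,1)$,
\[
M_n/n^\beta\longrightarrow\lambda\mu^\beta\quad\text{almost surely on survival}.
\]
Indeed, $q_n\le P_0(S_n\le b_0)=\exp(-(\lambda+o(1))(\mu n)^\beta)$ by \cite{GRR}. Conversely, take $R$ large. Since $E[H]<\infty$, we have $T_k\to\infty$, so with positive probability $\tau=\infty$ and $S_{n-1}\sim\mu n$. Also $G\le\log(1+W')$, where the weight $W'$ of the siblings is independent of $Y$. One last jump into $[b_0,2b_0]$ with $G\le b_0$ then gives the matching lower bound.

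\paragraph{Overview of the article.}
Section~\ref{sec:spine} recalls the spinal decomposition. Section~\ref{sec:walk} shows that $\log q_n$ and $\log r_n$ are insensitive to changes of the time and of the barrier that are of their own order. This replaces the usual ballot estimates in the proof of Theorem~\ref{th:main}, given in Section~\ref{sec:main}. Section~\ref{sec:stable} states the estimates for the stable case. They are used in Sections~\ref{sec:SH} and~\ref{sec:tight} and proved in Section~\ref{sec:proofs}. The letters $c,C$ denote positive constants which may change from line to line.

\section{The spinal decomposition}\label{sec:spine}

Let $\PP_x$ be the law of the BRW started at $x$, and $(\FF_n)$ its filtration. For $1\le k\le|u|$, define $T_k(u)$ by
\begin{equation}\label{Tu}
e^{-T_k(u)}=\max\Big(e^{-X_{u_{k-1}}},\ \sum_{w\text{ child of }u_{k-1}}e^{-X_w}\Big).
\end{equation}
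This is at most $\sup_jW_j$, so Doob's inequality gives
\begin{equation}\label{doob}
\PP_x(\exists u,k:\ T_k(u)<b)\le e^{b-x}.
\end{equation}

We use the measure $\PP^*_x$ of Lyons \cite{Lyo}, under which the tree carries a spine $(\xi_k)$. Spine particles reproduce according to the offspring law biased by $W_1$, and $\xi_k$ is chosen among the children $w$ of $\xi_{k-1}$ with probability proportional to $e^{-X_w}$. Given the $\sigma$-field $\mathcal G$ generated by the spine and the positions of its children, the siblings of spine particles start independent ordinary BRWs. The process $(X_{\xi_k},T_k(\xi_k))$ has the law of $(S_k,T_k)$ under $P_x$, and we identify the two. For non-negative $\FF_n$-measurable variables $F(u)$, the many-to-one formula reads
\begin{equation}\label{mto}
\EE_x\Big[\sum_{|u|=n}e^{-X_u}F(u)\Big]=e^{-x}\EE_x^*[F(\xi_n)].
\end{equation}
Call the sum on the left $N$. Applying \eqref{mto} to $F(u)N$ shows that, for a constant $B$,
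\begin{equation}\label{second}
\EE^*_x[N\mid\mathcal G]\le B\text{ on }\{F(\xi_n)>0\}\quad\Longrightarrow\quad\EE_x[N^2]\le B\,\EE_x[N].
\end{equation}

On survival, the generation sizes tend to infinity. Hence any event of positive probability is almost surely realized by the subtree of some particle. Apply this to the survival of the Galton-Watson tree in which each particle keeps at most $K-1$ children, all with displacement at most $K-1$. This tree is supercritical for large $K$, and grows exponentially when it survives. So there are $K,c_1>0$ such that, almost surely on survival,
\begin{equation}\label{growth}
\#\{|u|=j:\ X_u\le Kj\}\ge e^{c_1j}\quad\text{for all large }j.
\end{equation}

\section{The killed random walk}\label{sec:walk}

Call a step an \emph{up-step} if $1/R\le Y\le R$ and $G\le R$, and define \emph{down-steps} symmetrically. To \emph{steer} towards $y$ is to make an up-step when the walk is at or below $y$, and a down-step otherwise. Each steered step has probability bounded below. From $z$, the steered walk enters $[y-R,y+R]$ within $R|y-z|+1$ steps and stays there, and it satisfies $T_k\ge\min(y,z)-2R$.

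\begin{lemma}\label{lem:transport}
For every $\eps>0$ there is $v\in(0,1/2)$ such that, for all large $t$ and all $|y|\le vt$,
\[
P_0\big(|S_t-y|\le R,\text{ and }S_k\le t,\ T_k\ge\min(0,y)-2R\text{ for all }k\le t\big)\ge e^{-\eps vt}.
\]
\end{lemma}

\begin{proof}
By \eqref{A}, $\Lambda(s)=\log E[e^{sY}]$ is non-negative. By strict convexity it is positive for $s\ne0$. Hence $\Lambda(s)\ge c|s|$ for $|s|\ge\eps$, and its Legendre transform satisfies $I(\pm3v)\le3\eps v$ for small $v$. The lower bound in Cramér's theorem holds on $\mathbb R$ without moment assumptions \cite[Theorem 2.2.3]{DZ}. It provides $d\ge1$ and $D\ge R$ such that both events
\[
\{\pm S_d\ge2vd,\text{ and }|S_k|\le D,\ G_k\le D\text{ for all }k\le d\}
\]
have $P_0$-probability at least $e^{-4\eps vd}$.

Let $t_0=\lceil5DR\rceil$. First steer towards $3D$ for $t_0$ steps. Then make $\lfloor(t-2t_0)/d\rfloor$ blocks of the above kind, each in the direction of $y+3D$. For large $t$ there are enough blocks to end within $D$ of that point. Every block starts above $\min(0,y)+2D$, so $T_k\ge\min(0,y)$ during the blocks. Finally steer towards $y$. The path stays below $vt+5D$, and its probability is at least $ce^{-4\eps vt}$. As $\eps$ is arbitrary, the lemma follows.
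\end{proof}

Taking $y=0$ gives $r_n\ge q_n\ge e^{-o(n)}$. In the rest of this section and in the next, $p_n(b)$ stands for either $q_n(b)$ or $r_n(b)$, and $\ell_n=-\log p_n(b_0)$. Thus
\[
p_n(b)=P_0(T_k\ge-b\text{ for all }k\le n;\ S_n\le b),
\]
where the condition on the endpoint is dropped in the case $p=r$.

The next lemma shortens a path. Its counting argument is in the spirit of Kesten's use of patterns for self-avoiding walks \cite{Kes}.

\begin{lemma}\label{lem:delete}
For all $\delta,\eta>0$ there are $d\ge1$ and $c>0$ such that, for large $n$, all $j\le cn$ and all $b\ge0$,
\[
p_n(b)\le e^{\eta j}p_{n-jd}(b+\delta jd)+e^{-cn}.
\]
\end{lemma}

\begin{proof}
By steering, $\varpi=P_0(|S_d|\le\delta d)>0$ for $d\ge R/\delta$. Cut the first steps into $m=\lfloor n/d\rfloor$ blocks of length $d$. Call a block flat if its total displacement is at most $\delta d$ in absolute value, and let $F$ be the number of flat blocks. Deleting $j$ flat blocks changes the endpoint, and each remaining $T_k$, by at most $\delta jd$. Let $A$ be the event defining $p_n(b)$. Summing over all sets of $j$ blocks and using independence, we get
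\[
E_0\Big[\binom Fj\ind_A\Big]\le\binom mj\varpi^j\,p_{n-jd}(b+\delta jd).
\]
If $F\ge e^{-\eta/2}\varpi m$ and $j\le cn$ with $c$ small, then $\binom Fj/\binom mj\ge((F-j)/m)^j\ge e^{-\eta j}\varpi^j$. The event $\{F<e^{-\eta/2}\varpi m\}$ has exponentially small probability.
\end{proof}

\begin{proposition}\label{prop:stab}
Suppose $\ell_n\to\infty$. For every $C_0>0$, we have $-\log p_{n'}(b)\sim\ell_n$, uniformly in $|n'-n|\le C_0\ell_n$ and $b_0\le b\le C_0\ell_n$.
\end{proposition}

\begin{proof}
Put $B=C_0\ell_n=o(n)$ and let $n',n''\in[n-B,n+B]$. By monotonicity in $b$, it is enough to prove that $p_{n'}(B)\le e^{o(B)}p_{n''}(b_0)$ uniformly.

Fix $\eps>0$ and take $v$ from Lemma~\ref{lem:transport}. Apply Lemma~\ref{lem:delete} with $\delta=v/13$, $\eta=\eps v/13$ and $12B/v\le jd\le13B/v$. With $n_1=n'-jd$, it gives
\[
p_{n'}(B)\le e^{\eps B}p_{n_1}(2B)+e^{-cn'}.
\]
We now add $t=n''-n_1\in[11B/v,14B/v]$ steps. If $p=q$, use Lemma~\ref{lem:transport} and half of these steps to climb from $0$ into $[2B,2B+2R]$. Continue with $n_1$ steps realizing the event that defines $p_{n_1}(2B)$. They have $T_k\ge0$ and end in $[0,4B+2R]$. Use the other half to descend into $[-R,R]$. If $p=r$, use all $t$ steps to climb. In both cases,
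\[
p_{n''}(b_0)\ge e^{-14\eps B}p_{n_1}(2B).
\]
Since $e^{-cn'}\le p_{n''}(b_0)$ for large $n$, we obtain $p_{n'}(B)\le2e^{15\eps B}p_{n''}(b_0)$.
\end{proof}

\begin{lemma}\label{lem:perp}
Let $\Pi=\sum_{1\le k<\tau}e^{-T_k}$. There is $C_1$ such that $P_z(\Pi>C_1L)\le e^{-2L}$ for all $z\ge0$ and $L\ge1$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:transport}, for large $x$ there is $t\le Cx$ with $P_0(S_t<-x)\ge e^{-x/2}$. If the walk descends by more than $x$ between times $k$ and $k+t$, and $H_{k+t+1}\ge S_k-x$, then $T_{k+t+1}<0$. Therefore
\[
P_z(k<\tau\le k+t+1)\ge e^{-x/2}P_z(\tau>k,\ T_{k+1}\le x).
\]
Summing over $k$ gives $E_z[\#\{k<\tau:T_k\le x\}]\le(t+1)e^{x/2}$. Hence $A=\sup_zE_z[\Pi]$ is finite. The terms of $\Pi$ are at most $1$. As in Khas'minskii's lemma, Markov's inequality and the strong Markov property now give $P_z(\Pi>j(2A+1))\le2^{-j}$ for all $j\geq1$.
\end{proof}

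\begin{proof}[Proof of Corollary~\ref{cor}]
Reading $n$ steps backwards from $S_n$ gives a reversed walk with $\hat S_j=S_{n-j}$ and $\hat T_j=T_{n+1-j}$. Thus $q_n(b)\le\hat q_n(2b)$ and $\hat q_n(b)\le q_n(2b)$.

Let $m=\lfloor n/3\rfloor$. Condition on the first and last $m$ steps, and apply the Kolmogorov-Rogozin concentration inequality to the others. This gives $q_n\le Cn^{-1/2}r_m(b_0)\hat r_m(2b_0)$. Prefixing finitely many steps shows that
\[
r_m(b_0)\le CP_0(S_1,\dots,S_m>0)=:Cf_m,\qquad \hat r_m(2b_0)\le CP_0(S_1,\dots,S_m\le0)=:Cg_m.
\]
Decomposing at the first time of the maximum gives $\sum_{k=0}^mf_kg_{m-k}=1$, so $f_mg_m\le1/(m+1)$. Hence $q_n=O(n^{-3/2})$, and likewise for $\hat q_n$. Proposition~\ref{prop:stab} then applies to both walks and yields $\log\hat q_n\sim\log q_n$.
\end{proof}

\section{Proof of Theorem~\ref{th:main}}\label{sec:main}

In both cases we have $\ell_n\to\infty$ and $\ell_n=o(n)$. We begin with the first moment bounds. Fix $b\ge b_0$, and let $\Omega_b$ be the event that $T_k(u)\ge-b$ for all $u$ and $k$. By \eqref{doob}, $\PP(\Omega_b)\ge1-e^{-b}$. By \eqref{mto} and Proposition~\ref{prop:stab},
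\begin{align*}
\PP(M_n\le(1-\eps)\ell_n,\ \Omega_b)&\le e^{(1-\eps)\ell_n}q_n(\ell_n)=e^{-(\eps+o(1))\ell_n}&&(p=q),\\
\EE[W_n\ind_{\Omega_b}]&\le r_n(b)=e^{-(1+o(1))\ell_n}&&(p=r).
\end{align*}
This gives the lower bound on $M_n$ and the upper bound on $W_n$. The first estimate is summable when $\ell_n/\log n\to\infty$.

For the other direction, let $N_n=\sum_{|u|=n}e^{-X_u}\ind_{X_u\le\ell_n+2b_0}$ if $p=q$, and $N_n=W_n$ if $p=r$.

\begin{lemma}\label{lem:PZ}
For every $\eps>0$ and all large $n$, we have $\PP(N_n\ge e^{-(1+\eps)\ell_n})\ge e^{-\eps\ell_n}$.
\end{lemma}

We first finish the proof of the theorem. Let $j=\lceil\eps\ell_n\rceil$, so that $\ell_{n-j}\sim\ell_n$. Apply Lemma~\ref{lem:PZ} at time $n-j$, with parameter $\min(\eps,c_1\eps/3)$, to the subtrees of the particles counted in \eqref{growth}. When there are at least $e^{c_1j}$ of them, the conditional probability that all fail is at most $\exp(-e^{c_1\eps\ell_n/2})$. If one succeeds, then
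\[
M_n\le Kj+\ell_{n-j}+2b_0\quad(p=q),\qquad W_n\ge e^{-Kj-(1+\eps)\ell_{n-j}}\quad(p=r).
\]
For $p=q$ the failure probabilities are summable, because $q_n=O(n^{-3/2})$. Letting $\eps\to0$ proves Theorem~\ref{th:main}.\qed

\begin{proof}[Proof of Lemma~\ref{lem:PZ}]
Write $L=\ell_n$, take $v$ from Lemma~\ref{lem:transport}, and put $t=\lceil2L/v\rceil$. Call a particle $u$ of generation $n$ good if
\[
T_k(u)\ge-b_0\text{ and }X_{u_k}\le t\text{ for all }k\le t,\qquad\sum_{t<k\le n}e^{-T_k(u)}\le L^2e^{-L},
\]
and, when $p=q$, if also $X_u\le L+2b_0$. For large $n$, a good particle has $T_k(u)\ge-b_0$ for every $k$. Let $N\le N_n$ be the sum of $e^{-X_u}$ over good particles.

The spine is good if it climbs into $[L,L+2R]$ as in Lemma~\ref{lem:transport}, and its next $n-t$ steps, started from $b_0$, realize the event defining $p_{n-t}(b_0)$ with $\Pi\le C_1L$. By Lemma~\ref{lem:perp} and Proposition~\ref{prop:stab},
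\[
\EE[N]\ge e^{-3\eps L}\big(p_{n-t}(b_0)-e^{-2L}\big)\ge e^{-L-4\eps L}.
\]

Suppose that the spine is good, and let $w$ be a sibling of $\xi_k$. If $k\le t$, then $w$ can have good descendants only if $-b_0\le X_w\le t$. Its contribution to $\EE^*[N\mid\mathcal G]$ is therefore at most
\[
e^{-X_w}p_{n-k}(t+L+3b_0)=e^{-X_w}e^{-L+o(L)},
\]
by Proposition~\ref{prop:stab}. If $k>t$, its contribution is at most $e^{-X_w}$, and the same holds for $w=\xi_n$. By \eqref{Tu},
\[
\EE^*[N\mid\mathcal G]\le te^{b_0}e^{-L+o(L)}+L^2e^{-L}\le e^{-L+\eps L}.
\]
By \eqref{second} and the Paley-Zygmund inequality, $\PP(N\ge\EE[N]/2)\ge\frac14e^{-5\eps L}$. This proves the lemma, since $\eps$ is arbitrary.
\end{proof}

\section{Harmonic function and the tail of the killing time}\label{sec:stable}

We assume (B1)--(B3) from here to the end of Section~\ref{sec:proofs}. From now on $p>\gamma$ is a fixed exponent in an interval around $\gamma$ on which (B3) holds. Write
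\[
\bar x=x+b_0,\qquad\sigma_b=\inf\{k\ge0:S_k\ge b\},\qquad Qf(x)=E[f(x+Y);\,H\le x].
\]
We use three classical consequences of (B1), see \cite{BGT,Kal}. They are the bound $P(|Y|>x)=O(1/V(x))$, the functional limit theorem, and the local limit theorem of Gnedenko and Stone. The last one gives, for all $l\ge1$ and $A>0$,
\begin{equation}\label{llt}
\sup_yP_0(S_n\in[y,y+l])\le\frac{Cl}{a_n},\qquad\liminf_{n\to\infty}\inf_{|y|\le Aa_n}a_nP_0(|S_n-y|\le R)>0.
\end{equation}
Here we used that the stable density is positive, and that the span of a lattice walk is at most $2R$. Conditioning on the first half of the steps gives
\begin{equation}\label{low}
P_x(\tau>n,\ S_n\le l)\le C\,r_{\lfloor n/2\rfloor}(x)\,l/a_n.
\end{equation}
Also $P_x(\tau\le m)\le P_0(\min_{k\le m}S_k<-x/2)+mP(G>x/2)$, so that
\begin{equation}\label{short}
\lim_{\delta\to0}\limsup_{x\to\infty}P_x(\tau\le\delta V(x))=0.
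\end{equation}
These facts do not use (B3) and also hold for the reversed walk. The next four lemmas are proved in Section~\ref{sec:proofs}.

\begin{lemma}\label{lem:power}
We have $r_n=a_n^{-\gamma+o(1)}$. For every $\eps>0$ there is $C$ such that, for all $x\ge0$, $b\ge b_0$ and $n\ge m\ge0$,
\begin{align}
r_n(x)&\le C(1+x/b)^{\gamma+\eps}r_n(b),\label{potter}\\
r_{n-m}(x)&\le C(a_m+x)^{\gamma+\eps}r_n,\label{harnack}\\
E_x[\bar S_n^p;\,\tau>n]&\le C\bar x^pa_n^{p-\gamma+\eps}.\label{moment}
\end{align}
\end{lemma}

\begin{lemma}\label{lem:bridge}
For every $A>1$ there is $D$ with the following property. For every $D'>D$ there is $c>0$ such that, for large $z$, all $x,y\in[z,Az]$ and all integers $m\in[DV(z),D'V(z)]$,
\[
P_x(\tau>m,\ |S_m-y|\le R)\ge c/z.
\]
\end{lemma}

\begin{lemma}\label{lem:h}
We have $r_{n+1}\sim r_n$. The limit $h(x)=\lim_nr_n(x)/r_n$ exists and satisfies $Qh=h$. As $x\to\infty$, $h(x)=x^{\gamma+o(1)}$ and $h(x+1)\sim h(x)$. Moreover, $r_n\asymp1/h(a_n)$ and
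\[
\lim_{A\to\infty}\liminf_{n\to\infty}P_{b_0}(a_n/A\le S_n\le Aa_n\mid\tau>n)=1.
\]
\end{lemma}

By \eqref{potter}, it follows that $r_{\lfloor\eta n\rfloor}\asymp r_n$ for each fixed $\eta>0$.

\begin{lemma}\label{lem:repulsion}
Let $B_{J,n}$ be the event that, for some $k\in[J,n]$, we have $T_k\le a_k^{1/2}$ or $\max_{i\le k}S_i\ge a_{2k}^2$. There is $\kappa>0$ such that, for all $x\ge0$ and $n\ge J\ge1$,
\[
P_x(\tau>n,\ B_{J,n})\le C\bar x^p\,r_n\,J^{-\kappa}.
\]
\end{lemma}

\section{Proof of Theorem~\ref{th:SH}}\label{sec:SH}

The statements on $h$ and $r_n$ are contained in Lemmas~\ref{lem:power} and~\ref{lem:h}. We use a killed martingale as in \cite{BK}, and condition on an early generation as in \cite{BM19,BM}. Call $u$ \emph{alive} if $T_k(u)\ge0$ for all $k\le|u|$. For $1\le k\le n\le|u|$, set
\[
\Gamma_k^n(u)=\frac1{r_n}\sum_{w\text{ child of }u_{k-1}}e^{-X_w}r_{n-k}(X_w).
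\]

\begin{lemma}\label{lem:Gamma}
For every $x\ge b_0$,
\[
\lim_{A\to\infty}\limsup_{n\to\infty}\PP_x^*\Big(\max_{k\le n}k^2\Gamma_k^n(\xi_n)>A\ \Big|\ \tau>n\Big)=0.
\]
\end{lemma}

\begin{proof}
Write $\Gamma_k=\Gamma_k^n(\xi_n)$ and fix $J$. Under the conditioned law, given the children of $\xi_{k-1}$, the child $w$ becomes $\xi_k$ with probability proportional to $e^{-X_w}r_{n-k}(X_w)$. By \eqref{Tu}, the children with $r_{n-k}(X_w)<r_n\Gamma_ke^{T_k}/(Jk^2)$ carry at most a fraction $1/(Jk^2)$ of this weight. So, outside an event of probability at most $2/J$, \eqref{harnack} gives
\[
\Gamma_k\le Jk^2e^{-T_k}\frac{r_{n-k}(S_k)}{r_n}\le CJk^2e^{-T_k}(a_k+S_k)^p\quad\text{for all }k\le n.
\]
Outside $B_{J,n}$, this bounds $k^2\Gamma_k$ by a constant depending only on $J$. We conclude by Lemma~\ref{lem:repulsion}.
\end{proof}

Fix $x\ge b_0$ and work under $\PP_x$. Put
\[
W_n'=\sum_{|u|=n,\ u\text{ alive}}e^{-X_u},\qquad D_n=\sum_{|u|=n,\ u\text{ alive}}h(X_u)e^{-X_u}.
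\]
Since $Qh=h$, $(D_n)$ is a non-negative martingale with mean $h(x)e^{-x}>0$. Call its limit $D_\infty$. By \eqref{harnack}, \eqref{moment} and dominated convergence, for each fixed $j$,
\begin{equation}\label{cond}
\EE_x[W_n'/r_n\mid\FF_j]=\sum_{|v|=j,\ v\text{ alive}}e^{-X_v}\frac{r_{n-j}(X_v)}{r_n}\underset{n\to\infty}\longrightarrow D_j\quad\text{in }L^1.
\end{equation}

Let $\delta\in(0,1)$. Let $U$ be the part of $W_n'/r_n$ coming from particles with $\sum_{j<k\le n}\Gamma_k^n(u)\le\delta$. By \eqref{mto} and Lemma~\ref{lem:Gamma}, we have $\limsup_n\EE_x[W_n'/r_n-U]\le\delta$ for all large $j$.

Write $U=\sum_{|v|=j}U_v$ according to the ancestor in generation $j$. The $U_v$ are independent given $\FF_j$. Decomposing along the spine gives $\EE^*_x[U_{\xi_j}\mid\mathcal G]\le\sum_{j<k\le n}\Gamma_k^n(\xi_n)$. Hence, by \eqref{mto},
\[
\EE_x[\operatorname{Var}(U\mid\FF_j)]\le\EE_x\Big[\sum_{|v|=j}U_v^2\Big]\le\delta\,\EE_x[U]\le C\delta.
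\]
Together with \eqref{cond}, this shows that $\limsup_n\EE_x|W_n'/r_n-D_j|\le C\sqrt\delta$ for all large $j$. Therefore $(D_j)$ is Cauchy in $L^1$, $\EE_x[D_\infty]>0$, and $W_n'/r_n\to D_\infty$ in $L^1$.

Now start the BRW at $0$ and translate it by $x$. By \eqref{doob}, all translated particles are alive with probability at least $1-e^{-x}$. On that event, $W_n/r_n$ converges in probability to the finite almost sure limit of $\sum_{|u|=n}h(X_u+x)e^{-X_u}$. As $x$ is arbitrary, the martingale $W_n$ tends to $0$, so $M_n\to\infty$ almost surely. Since $h(y+x)\sim h(y)$ as $y\to\infty$, we may replace $h(X_u+x)$ by $h(X_u)$. This proves both convergences.

Finally, $\PP(Z_\infty>0)>0$ because $\EE_x[D_\infty]>0$. Moreover $Z_\infty\ge e^{-X_v}Z_\infty^{(v)}$ for every particle $v$, where $Z_\infty^{(v)}$ is the limit for the subtree of $v$. By the remark preceding \eqref{growth}, $Z_\infty>0$ almost surely on survival.\qed

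\section{Proof of Theorem~\ref{th:tight}}\label{sec:tight}

The lemmas of Section~\ref{sec:stable} now hold for both walks. In this section,
\[
\ell=\ell(n)=\log\frac{a_n}{r_n\hat r_n}=O(\log n),
\]
which is non-decreasing in $n$. We will repeatedly condition on the first and last portions of a path and apply \eqref{llt} to the middle one. For instance, this gives
\[
q_n\le Cr_{\lfloor n/3\rfloor}\hat r_{\lfloor n/3\rfloor}(2b_0)/a_n\le Ce^{-\ell}.
\]
As in \cite{Aid}, we raise the barrier along the last part of the path.

\paragraph{Upper bound on the minimum.}
By Lemmas~\ref{lem:h}, \ref{lem:repulsion} and~\ref{lem:Gamma}, there is $A$ such that for large $m$, starting from $b_0$, the events
\begin{align*}
\mathcal E&=\Big\{\tau>m,\ a_m/A\le S_m\le Aa_m,\ \sum_{k\le m}\Gamma_k^m(\xi_m)\le A\Big\},\\
\hat{\mathcal E}&=\Big\{\hat\tau>m,\ a_m/A\le\hat S_m\le Aa_m,\ \sum_{k\le m}e^{-\hat T_k}\le A\Big\}
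\end{align*}
have probabilities at least $r_m/2$ and $\hat r_m/2$. Let $m=\lfloor\eta n\rfloor$ with $\eta$ small, and $z=a_m/(2A)$. Start the BRW at $b_0$, and call a particle $u$ of generation $n$ good if:
\begin{itemize}
\item its first $m$ steps realize $\mathcal E$;
\item its last $m$ steps, reversed and started from $b_0$, realize $\hat{\mathcal E}$;
\item $T_k(u)\ge z$ for $m<k\le n-m$, and $X_u-\ell\in[b_0,2b_0]$.
\end{itemize}
Given the two ends, the condition on $X_u$ says that $X_{u_{n-m}}$ is within $R$ of $\ell+\hat S_m+R$. After subtracting $z$, this target and $X_{u_m}$ both lie in $[z,4A^2z]$. For small $\eta$, Lemma~\ref{lem:bridge} applies to the middle portion. So the spine is good with probability at least $cr_m\hat r_m/a_n\ge ce^{-\ell}$. The same construction with endpoint in $[b_0,2b_0]$ gives $q_n\ge ce^{-\ell}$. Thus $q_n\asymp e^{-\ell}$.

Let $N$ be the sum of $e^{\ell-X_u}$ over good particles, so that $\EE_{b_0}[N]\ge c$. Suppose that the spine is good. A sibling $w$ of $\xi_k$ with $k\le m$ contributes to $\EE^*_{b_0}[N\mid\mathcal G]$ at most
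\[
Ce^{\ell-X_w}r_{m-k}(X_w)\hat r_m/a_n\le Ce^{-X_w}r_{m-k}(X_w)/r_m.
\]
These terms sum to at most $CA$. All other contributions sum to at most
\[
\sum_{m<k\le n}e^{\ell-T_k}\le ne^{\ell-z}+A\le C.
\]
By \eqref{second}, $N>0$ with probability bounded below, so $\PP(M_n\le\ell+b_0)\ge c$. Apply this to the subtrees of the particles counted in \eqref{growth}, with $j$ fixed. We find that $\limsup_n\PP(M_n>\ell+b_0+Kj,\text{ survival})$ tends to $0$ as $j\to\infty$.

\paragraph{Lower bound on the minimum.}
Fix $x\ge b_0$ and work under $\PP_x$. By \eqref{doob}, it suffices to show that the probability that some alive $u$ of generation $n$ has $X_u\le\ell-y$ tends to $0$ as $y\to\infty$, uniformly in large $n$.

For such a particle, let $i$ be the least integer such that $T_k(u)\ge\ell-i$ for all $n/2<k\le n$. Then $y\le i\le\ell+1$ and $X_u\in[\ell-i,\ell]$. Put $J=\lceil e^{\eps i}\rceil$, with $\eps$ so small that $J\le n/10$ for large $n$. Reverse the last $\lceil n/2\rceil$ steps and start them from $i$. The resulting walk is not killed. By minimality of $i$, there is $k>n/2$ with $T_k(u)<\ell-i+1$, and then $\hat T_{n+1-k}\le i+1$.

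By \eqref{mto} and Lemma~\ref{lem:repulsion}, the expected number of such particles with a given $i$, whose reversed walk realizes $B_{J,\lceil n/2\rceil}$, is at most
\begin{equation}\label{irr}
Ce^\ell\,r_{\lfloor n/4\rfloor}(x)\,\frac{i}{a_n}\,i^{\hat p}\,\hat r_{\lceil n/2\rceil}J^{-\hat\kappa}\le Ci^{\hat p+1}e^{-\hat\kappa\eps i}.
\end{equation}

Consider the remaining particles, and take $y$ so large that $a_J^{1/2}>i+1$. Then $k>n-J$. Moreover, the ancestor $v=u_{n-J}$ is alive, satisfies $T_{k'}(v)\ge\ell-i$ for $n/2<k'\le n-J$, and has $X_v\le\ell-i+a_{2J}^2$. The sum of $e^{-X_v}$ over all $v$ with these properties has expectation at most
\[
Cr_{\lfloor n/4\rfloor}(x)\,\frac{a_{2J}^2}{a_n}\,\hat r_{\lfloor n/4\rfloor}(a_{2J}^2)\le Ce^{-\ell}J^{C_2},
\]
by \eqref{potter}, where $C_2$ does not depend on $\eps$. By \eqref{doob}, the subtree of $v$ contains a value $T_k(u)<\ell-i+1$, $k>|v|$, with probability at most $e^{\ell-i+1-X_v}$. So this case has probability at most $Ce^{-i}J^{C_2}$. For $\eps<1/C_2$, this bound and \eqref{irr} are both summable in $i$. Summing over $i\ge y$ completes the proof.\qed

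\section{Proofs of Lemmas~\ref{lem:power} to~\ref{lem:repulsion}}\label{sec:proofs}

Throughout this section, $s<\gamma<s'<p$ are exponents close to $\gamma$.

\begin{proof}[Proof of Lemma~\ref{lem:power}]
We use power functions as Lyapunov functions, following Lamperti \cite{Lam}. Put $f_t(x)=(x+x_1)^t$. Since $\{H\le x\}\subset\{H\le x+x_1\}$, (B3) gives, for $x_1$ large and all $x\ge0$,
\begin{equation}\label{lyap}
Qf_s(x)\le f_s(x)\Big(1-\frac c{V(\bar x)}\Big),\qquad Qf_p(x)\le f_p(x)\Big(1+\frac C{V(\bar x)}\Big).
\end{equation}
The first inequality yields, for $b\ge b_0$,
\begin{gather}
P_x(\sigma_b<\tau)\le C(\bar x/b)^s,\qquad P_{b_0}(\sigma_b\wedge\tau>n)\le Ce^{-cn/V(b)},\label{up}\\
E_x\Big[\sum_{k<\tau}\bar S_k^s/V(\bar S_k)\Big]\le C\bar x^s.\label{green}
\end{gather}
By the second inequality and \eqref{green}, the steps made from below $b$ add at most $Cb^{p-s}\bar x^s$ to the expectation of $f_p$. Hence, for $b\ge x\vee b_0$ and all $n$,
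\begin{equation}\label{exit}
E_x[\bar S^p_{\sigma_b\wedge n};\ \sigma_b\wedge n<\tau]\le Cb^{p-s}\bar x^s.
\end{equation}
A step made from above $b$ multiplies that expectation by at most $1+C/V(b)$. Taking $b\asymp a_n$ and using Gronwall's lemma gives \eqref{moment}.

For $x_2$ large, (B3) shows that $g(x)=(x^{s'}-x_2^{s'})^+$ satisfies $Qg\ge g$. By \eqref{exit}, optional stopping applies at $\sigma_b\wedge\tau$. For $2x_2\le x\le b$, Hölder's inequality then gives
\[
cx^{s'}\le E_x[S_{\sigma_b}^{s'};\,\sigma_b<\tau]\le P_x(\sigma_b<\tau)^{1-s'/p}\,(Cb^{p-s}x^s)^{s'/p}.
\]
So $P_x(\sigma_b<\tau)\ge c(x/b)^{s'(p-s)/(p-s')}$. Taking $s,s'$ close to $\gamma$, and starting with up-steps if $x<2x_2$, we get
\begin{equation}\label{down}
P_x(\sigma_b<\tau)\ge c(x/b)^{\gamma+\eps},\qquad b_0\le x\le b.
\end{equation}
By monotonicity, $r_n(b)\ge P_b(\sigma_x<\tau)r_n(x)$ for $x\ge b$, which proves \eqref{potter}. By \eqref{short}, $r_n(Aa_n)\ge1/2$ for a suitable $A$ and large $n$, so $r_n\ge ca_n^{-\gamma-\eps}$. The matching upper bound follows from \eqref{up} with $b=a_n^{1-\eps}$.

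For large $m$ and $b=a_m^{1-\eps}$, \eqref{low} now gives $P_{b_0}(\tau>m,\ S_m\ge b)\ge r_m/2$. Thus $r_n\ge r_mr_{n-m}(b)/2$, and \eqref{potter} gives
\[
r_{n-m}(x)/r_n\le Ca_m^{\gamma+\eps}(1+x/b)^{\gamma+\eps}\le C(a_m+x)^{(1+\eps)(\gamma+\eps)}.
\]
For bounded $m$, use instead $r_n\ge cr_{n-m}$, obtained by making $m$ up-steps. This proves \eqref{harnack}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:bridge}]
Let $\theta>0$ be small and $z$ large. Let $x,y\ge z$ with $|x-y|\le3\theta z$, and let $t\in[V(\theta z),3V(\theta z)]$ be an integer. By \eqref{llt}, $P_x(|S_t-y|\le R)\ge c/(\theta z)$. Distinguish whether killing occurs in the first or the second half of the steps, and reverse time in the second case. By \eqref{llt} applied to the other half,
\[
P_x(\tau\le t,\ |S_t-y|\le R)\le\frac C{\theta z}\big(P_z(\tau\le t)+\hat P_{z-R}(\hat\tau\le t)\big).
\]
These constants do not depend on $\theta$. By \eqref{short}, we can fix $\theta$ so that $P_x(\tau>t,\ |S_t-y|\le R)\ge c/z$.

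For general $x,y,m$, cut $m$ into $J$ durations in $[V(\theta z),3V(\theta z)]$. If $D$ is large, then $J\ge A/\theta$, while $J$ is bounded in terms of $D'$. For $j<J$, require the walk to lie in $x+(y-x)j/J+[0,\theta z]$ after the $j$-th piece. Summing the previous bound over disjoint windows shows that each of these moves has probability at least $c$. The last move has probability at least $c/z$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:h}]
\emph{Limit points.} For fixed $x$, by \eqref{low} and Lemma~\ref{lem:power},
\[
r_n(x)-r_{n+1}(x)\le P_x(\tau>n,\ S_n\le a_n^{1/2})+r_n(x)P(H>a_n^{1/2})=o(r_n).
\]
By Helly's theorem, every subsequence of $r_n(\cdot)/r_n$ has a further subsequence converging at every point. Let $h$ be such a limit. It is non-decreasing, $h(b_0)=1$, and it inherits \eqref{potter}. By dominated convergence, $Qh=h$. By \eqref{exit} and optional stopping,
\begin{equation}\label{rep}
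h(x)=E_x[h(S_{\sigma_b});\,\sigma_b<\tau],\qquad b\ge x\vee b_0.
\end{equation}
Combining \eqref{rep}, \eqref{potter} and \eqref{exit}, we obtain
\begin{equation}\label{hpower}
c(b/x)^s\le h(b)/h(x)\le C(b/x)^{s'},\qquad b_0\le x\le b.
\end{equation}
Since $\rho>0$, the stable process enters $(0,\infty)$ immediately. By \eqref{short} and the functional limit theorem, $P_b(\sigma_{(1+\eta)b}<\tau)$ is therefore close to $1$ for small $\eta$ and large $b$. Hence
\begin{equation}\label{reg}
\lim_{\eta\to0}\limsup_{b\to\infty}h((1+\eta)b)/h(b)=1.
\end{equation}

\emph{Overshoot.} Write $\gamma=\theta p+(1-\theta)s$. The function $\theta t^p+(1-\theta)t^s-t^\gamma$ is non-negative on $[0,\infty)$ and at least $ct^p$ on $[2,\infty)$. So (B3) implies
\[
E[(1+Y/y)^p;\ H\le y,\ Y>y]\le C/V(y),\qquad y\ge b_0.
\]
With \eqref{hpower}, this gives, for $0\le y<b$, $b\ge b_0$ and $A\ge3$,
\begin{equation}\label{jump}
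E[h(y+Y);\ H\le y,\ y+Y>Ab]\le C\frac{h(\bar y)}{V(\bar y)}\Big(\frac{\bar y}{Ab}\Big)^{p-s'}.
\end{equation}
Let $b_0\le x\le b$. The killed walk enters the band $\{2^jb_0\le\bar y<2^{j+1}b_0\}$ with $P_x$-probability at most $Ch(x)/h(2^jb_0)$. For $j\ge1$ this follows from $Qh=h$, and for $j=0$ from $h(x)\ge1$. Once there, it makes at most $CV(2^jb_0)$ visits on average, by \eqref{green}. Summing \eqref{jump} over the bands, we get
\[
E_x[h(S_{\sigma_b});\ \sigma_b<\tau,\ S_{\sigma_b}>Ab]\le CA^{s'-p}h(x).
\]
Fix $A$ so that this is at most $h(x)/2$. By \eqref{rep}, $P_x(\sigma_b<\tau,\ S_{\sigma_b}\le Ab)\ge ch(x)/h(b)$. By Lemma~\ref{lem:bridge}, for each $\eta\in(0,1)$ there is $c_\eta>0$ such that, for all $x\ge b_0$ and all large $b\geq x$,
\begin{equation}\label{visit}
P_x\big(\exists k<\tau:\ S_k\in[b,(1+\eta)b]\big)\ge c_\eta h(x)/h(b).
\end{equation}

\emph{Uniqueness.} Let $h'$ be another limit point. Put $g=h'/h$ on $[b_0,\infty)$ and $g_*=\liminf_{x\to\infty}g(x)$. Letting $b\to\infty$ in \eqref{rep} gives $h'\ge g_*h$, so $g_*\le1$. The function $h'-g_*h$ is non-negative and $Q$-invariant. By optional stopping and \eqref{visit},
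\[
g(x)-g_*\ge c_\eta\limsup_{b\to\infty}\ \inf_{[b,(1+\eta)b]}(g-g_*).
\]
The left-hand side can be made arbitrarily small, so the right-hand side is zero. The infimum of $g$ over $[b,(1+\eta)b]$ is at least $g(b)h(b)/h((1+\eta)b)$. By \eqref{reg}, it follows that $g(b)\to g_*$. Then \eqref{rep} gives $h'=g_*h$, and evaluating at $b_0$ gives $h'=h$. Thus $r_n(\cdot)/r_n$ converges. The stated properties of $h$ follow from \eqref{hpower} and \eqref{reg}.

\emph{Order of $r_n$.} For a suitable $A$, \eqref{short} and \eqref{visit} give $r_n\ge\frac12P_{b_0}(\sigma_{Aa_n}<\tau)\ge c/h(a_n)$. Next, $E_{b_0}[h(S_n);\tau>n]=1$. By \eqref{low} and Markov's inequality, for fixed $\delta>0$ and large $n$,
\[
r_n\le C\delta\,r_{\lfloor n/2\rfloor}+1/h(\delta a_n).
\]
Multiply by $h(a_n)$ and take $\delta$ small. By \eqref{hpower} and induction, $r_nh(a_n)$ is bounded. The same two estimates now show that, for large $n$,
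\[
P_{b_0}\big(S_n\notin[a_n/A,Aa_n]\bigm|\tau>n\big)\le C(A^{-1}+A^{-s}).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:repulsion}]
For $m\le n$, let
\[
F_m=\Big\{\min_{m/2<k\le m}T_k\le a_m^{1/2}\Big\}\cup\Big\{\max_{k\le m}S_k\ge a_m^2\Big\}.
\]
On $\{\tau>m\}$ the minimum above is non-negative. Given all steps except those with index in $(m/4,m/2]$, the first event then confines the sum of these steps to an interval of length $a_m^{1/2}$. By \eqref{llt}, \eqref{up} and Lemma~\ref{lem:power},
\[
P_x(F_m,\ \tau>m)\le Cr_{\lfloor m/4\rfloor}(x)a_m^{-1/2}+C\bar x^sa_m^{-2s}\le C\bar x^pa_m^{-\gamma-\kappa_0},
\]
where $\kappa_0=\min(1/3,\gamma/2)$. By the Markov property, \eqref{harnack}, Hölder's inequality and \eqref{moment},
\begin{align*}
P_x(F_m,\ \tau>n)&\le Cr_nE_x[(a_m+S_m)^{\gamma+\eps};\ F_m,\ \tau>m]\\
&\le Cr_n\bar x^p\big(a_m^{-\gamma-\kappa_0}\big)^{1-(\gamma+\eps)/p}\big(a_m^{p-\gamma+\eps}\big)^{(\gamma+\eps)/p}.
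\end{align*}
As $\eps\to0$, the exponent of $a_m$ tends to $-\kappa_0(1-\gamma/p)<0$. So the right-hand side is at most $Cr_n\bar x^pm^{-\kappa}$ for some $\kappa>0$. Finally, $B_{J,n}$ is contained in the union of the $F_m$ over those $m=\lfloor2^{-i}n\rfloor$, $i\geq0$, that are at least $J$.
\end{proof}

\section{Proof of Equation (\ref{psi})}\label{sec:psi}

Let $\mathcal L$ be the generator of the stable process. By the convergence criteria for triangular arrays \cite{Kal}, we have $V(x)E[f(Y/x)-f(0)]\to\mathcal Lf(0)$ for every bounded continuous $f$ that is $C^2$ near $0$. For $0<s<\alpha$, Potter's bounds give
\begin{equation}\label{ui}
\lim_{A\to\infty}\limsup_{x\to\infty}V(x)E[(Y/x)^s;\,Y>Ax]=0.
\end{equation}
So the convergence extends to $f(y)=((1+y)^+)^s$. For this function, $\mathcal Lf(0)$ is the Lamperti exponent of the stable process killed below zero. It is known \cite[Chapter 5]{KP} to equal
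\[
-\frac{\Gamma(\alpha-s)\Gamma(1+s)}{\Gamma(\alpha\bar\rho-s)\Gamma(1-\alpha\bar\rho+s)}=\frac1\pi\Gamma(\alpha-s)\Gamma(1+s)\sin\big(\pi(s-\alpha\bar\rho)\big).
\]

It remains to check that $V(x)E[f(Y/x);\,H>x]\to c_*$. Fix a small $\eta>0$ and recall that $H=G+Y^-$.
\begin{itemize}
\item The event $\{|Y|\le\eta x\}$ contributes $c_*+O(\eta)+o(1)$, by \eqref{hardy}.
\item The event $\{|Y|>\eta x,\ G>\eta x\}$ contributes $o(1)$, by \eqref{hardy} and \eqref{ui}.
\item On the remaining event, $H>x$ forces $Y<-(1-\eta)x$. Then $f(Y/x)\le\eta^s$, and the contribution is $O(\eta^s)$.
\end{itemize}
Letting $\eta\to0$ proves \eqref{psi}.

\end{document}
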